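# Möbius invariance of strongly correlated Gaussian percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the excursion set $\{f\ge0\}$ of a planar isotropic Gaussian field whose covariance decays like $|x|^{-a}$, for instance the Cauchy field. For every sufficiently small $a>0$, we prove that crossing probabilities are asymptotically invariant under Möbius transformations, and that near-critical perturbations transform with dimension $a/2$. We also prove that no other conformal map has this property. Thus these models have global but not local conformal invariance. The proof uses no integrability. Its main ingredient is a local exchange of colours around pivotal points, which applies to spatially inhomogeneous fields.

## 1. Main results

Let $f$ be a centered, continuous, stationary Gaussian field on $\mathbb R^2\simeq\mathbb C$ with covariance $\kappa$, and let $\mathcal D_p=f^{-1}([-p,+\infty[)$. Rivera and Vanneuville [RV] proved that, for the Bargmann–Fock field, $\mathcal D_p$ has an unbounded component exactly when $p>0$. The same threshold is now known for many other fields [MRV]. At $p=0$, crossing probabilities stay bounded away from $0$ and $1$ as soon as $\kappa$ is non-negative and isotropic [BG, KT]. The question behind these works is to describe $\mathcal D_0$ at large scales, and above all to find its symmetries.

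When $\kappa$ decays fast, one expects the behaviour of critical Bernoulli percolation, for which Smirnov [Sm] proved conformal invariance on the triangular lattice. When $\kappa(x)\sim|x|^{-a}$ with $a<3/2$, Weinrib [We] predicted a different universality class for each $a$. Simulations by Javerzat, Grijalva, Rosso and Santachiara [JGRS] suggest that these classes are conformally invariant too. We determine their conformal symmetries when $a$ is small.

**Condition 1.1** (depends on $a>0$). The covariance $\kappa$ is isotropic, $C^2$ and strictly positive, and $\kappa(x)=|x|^{-a}+O(|x|^{-2})$ as $|x|\to\infty$.

The main example is the Cauchy kernel $\kappa(x)=(1+|x|^2)^{-a/2}$.

A **quad** $Q$ is a smooth embedding in the plane of a neighbourhood of $[0,1]^2$. For $R>0$ and a smooth function $u$, let $\mathrm{Cross}_u(RQ)$ be the event that
$$\{x:\ f(x)+R^{-a/2}u(x/R)\ge0\}\cap RQ([0,1]^2)$$
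contains a path from $RQ(\{0\}\times[0,1])$ to $RQ(\{1\}\times[0,1])$. For $u=0$ this is a crossing by $\mathcal D_0$.

**Theorem 1.2.** *There exists $a_0>0$ such that the following holds for each $a\in]0,a_0[$. For every $Q$ and $u$, the probability of $\mathrm{Cross}_u(RQ)$ converges as $R\to\infty$ to a limit $\Phi_a(Q,u)$, which is the same for all fields satisfying Condition 1.1. For every Möbius transformation $g$ with no pole on $Q$,*
$$\Phi_a(g\circ Q,\,u)=\Phi_a\big(Q,\ |g'|^{a/2}\,u\circ g\big).$$
*In particular, the critical crossing probability $\Phi_a(Q):=\Phi_a(Q,0)$ is Möbius invariant.*

For Bernoulli percolation, the limit is invariant under all conformal maps. Here the situation is opposite.

**Theorem 1.3.** *Let $a\in]0,a_0[$ and let $\psi$ be a conformal map on a domain $U$. If $\Phi_a(\psi\circ Q)=\Phi_a(Q)$ for every quad $Q$ in $U$, then $\psi$ is a Möbius transformation.*

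In particular, $\Phi_a(Q)$ is not a function of the conformal modulus of $Q$, and no analogue of Cardy's formula holds. The constant $a_0$ given by the proof is very small. We say nothing about larger $a$, nor about the joint law of several crossings.

**Organization of the paper.**

- In Section 2, we explain the strategy and state the intermediate results.
- In Section 3, we deduce Theorems 1.2 and 1.3 from them.
- In Sections 4 to 7, we prove the intermediate results.

**Related works.** For fields such as the Cauchy field, Muirhead [Mu] proved box-crossing estimates for the nodal set and suggested that crossing probabilities have a limit depending only on $a$ and on the shape. Muirhead and Severo [MS] computed subcritical decay rates. Recent preprints of OpenAI [OA] treat Cardy's formula for short-range models such as Voronoi percolation; we do not use them. In the physics literature, the long-range Ising model is argued to have global but not local conformal invariance [PRRZ].

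Several of our tools adapt known ideas.

- The OSSS inequality is applied scale by scale in [Mu], and crossing thresholds are studied as random variables in [MRV].
- Section 5 is inspired by the cluster-counting argument of Aizenman, Kesten and Newman [AKN].
- Section 6 replaces the arm separation and coupling arguments of [Ke, GPS] by a surgery in the spirit of Aizenman and Grimmett [AG]. Performing surgery with bump functions at well-behaved scales is a technique of Gwynne and Miller [GM].

## 2. Proof strategy and intermediate results

The kernel $|x-y|^{-a}$ is Möbius covariant. Pulling $f$ back by $g$, and multiplying by $|g'|^{a/2}$, therefore changes its covariance essentially only at short distances, in a way that varies slowly in space. We interpolate between the two fields.

The derivative of a crossing probability is a sum, over pivotal points, of a local field $\dot G$. The total weight of pivotal points is $O(R^{a/2})$. We show that, except for a proportion $R^{-\delta}$, each pivotal point lies in a disk inside which the colours can be exchanged. This reverses the sign of $\dot G$, so these contributions cancel. Since $\delta$ does not depend on $a$, the derivative is small when $a$ is small.

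Throughout, $a_0$ is a small absolute constant. The constants $c,C$ and the exponents **depend neither on $a$ nor on $f$**, unless this is indicated. All statements hold for $R$ large enough, depending on $a$, $f$ and the other fixed data.

### 2.1 A decomposition into scales

Let $q$ be the density of $\sum_{i\ge1}2^{-i}U_i$, where the $U_i$ are independent and uniform in the disk $B(1/4)$. It is smooth, radial and supported in $B(1/4)$. The characteristic function of $U_1$ is $O(|\xi|^{-3/2})$, so
$$|\hat q(2^m\xi)|\le C(1+2^m|\xi|)^{-3/2}|\hat q(\xi)|\qquad(m\ge1).\tag{2.1}$$
Let $q_s=s^{-2}q(\cdot/s)$, let $W$ be a white noise on $\mathbb R^2\times]0,\infty[$, and set
$$X_r(x)=\iint_{s\ge r}s^{(1-a)/2}q_s(x-y)\,W(dy,ds).$$
Its covariance is $\kappa_r(x)=\int_r^\infty s^{-1-a}(q*q)(x/s)\,ds$. We have $\lambda^a\kappa_r(\lambda\cdot)=\kappa_{r/\lambda}$, and $\kappa_r(x)=m_a|x|^{-a}$ for $|x|\ge r$, for some $m_a>0$. From now on we multiply $f$ and $u$ by $\sqrt{m_a}$.

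Let $W_k$ be the restriction of $W$ to $s\in[2^k,2^{k+1}[$. Let $\varphi_k=S_kW_k$ be its contribution to the above integral, and let $\sigma_k=2^{-ka/2}$. The operator $S_k$ has range $2^{k-1}$, and $|S_kb|\le C\sigma_k\|b\|_2$.

Taking $b(y,s)$ proportional to a function $\chi(y)$, we get
$$S_kb=\sigma_k\,\bar q_k*\chi,\qquad \|b\|_2\le C2^{-k}\|\chi\|_2,$$
where $\bar q_k$ is a radial probability density supported in $B(2^{k-1})$. We call this function the **bump of $\chi$ at scale $k$**. If $\mathbb P^b$ is the law of the noise shifted by $b$, then the Cameron–Martin formula and Cauchy–Schwarz give
$$\mathbb P^b[E]^2\le e^{\|b\|_2^2}\,\mathbb P[E].\tag{2.2}$$

### 2.2 A discretization procedure

Let $N=R^{1/100}$. Let $\tau\in[N^{-1},2N^{-1}]$ and $L=2^{k_0}\in[N^{1/4},2N^{1/4}]$ be powers of $2$. As in [RV], we use the face-centered square lattice with mesh $\tau$, which is a triangulation. Let $(\zeta_x)$ be i.i.d. standard Gaussian variables on its sites.

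Given a field $\mathsf f$, we put $F=\mathsf f+\tau\zeta$ and colour $x$ black if $F(x)>0$, and white otherwise. Clusters are black unless stated otherwise. Disks and annuli stand for their lattice approximations.

A **seed kernel** is a radial function $\gamma$ with values in a Hilbert space, supported in $B(L/2)$, such that $\|\gamma\|_2+\|\nabla\gamma\|_2\le C_f$. Here $C_f$ may depend on $f$ but not on $R$. The kernel is **positive** if the covariance $\gamma*\gamma$ is non-negative.

We denote by $W_-$ an independent vector-valued white noise. The **noise of scale at most $k$** consists of $W_-$, $\zeta$ and the $W_j$ with $j\le k$.

**Proposition 2.1.** *Let $f$ satisfy Condition 1.1, and let $g$ be a Möbius map with no pole in a compact set $\Omega$. Put*
$$f^g(x)=|g'(x/R)|^{a/2}f(Rg(x/R)).$$
*There are positive seed kernels $(\gamma_x)_{x\in R\Omega}$, with $\|\gamma_x-\gamma_y\|_2\le R^{-0.45}$ for $|x-y|\le N$, such that the following holds. Let $G(x)=\int\gamma_x(x-y)W_-(dy)$. One can couple $f^g$ with $F=G+X_L+\tau\zeta$ so that, with probability at least $1-1/R$,*
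$$|f^g(y)-F(x)|\le N^{-1/1000}\quad\text{for all sites $x$ and points $y$ in $R\Omega$ with }|x-y|\le2\tau.$$
*If $g$ is the identity, then $\gamma_x$ does not depend on $x$.*

### 2.3 A differential formula

Let $Y$ be a function of finitely many colours. Let $\nabla_xY$ be its increment when $x$ turns from white to black, and let $\pi_\tau$ be the density of $\tau\zeta_x$. Put
$$\mu_Y(x)=\mathbb E[\nabla_xY\,\pi_\tau(\mathsf f(x))].$$
Conditionally on $\mathsf f$, the colours are independent. By Russo's formula, the derivative of $\mathbb EY$ in a direction $v$ independent of $\zeta$ is
$$\sum_x\mathbb E\big[v(x)\,\nabla_xY\,\pi_\tau(\mathsf f(x))\big].\tag{2.3}$$

**Lemma 2.2.** *Assume that $\varphi_k$ is a component of $\mathsf f$. Let $v=S_kb\ge0$, and let $Y$ be non-decreasing in the colours on the support of $v$. Then:*

1. *$\sum_xv(x)\mu_Y(x)\le\|b\|_2\,(\max Y-\min Y)$.*
2. *If $\|b\|_2\le M$, then $\mathbb E\big[(Y(F+v)-Y(F))\mathbf 1_{|\langle W_k,b\rangle|\le M}\big]\le C(M)\sum_xv(x)\mu_Y(x)$.*

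*Both items also hold conditionally on any part of the noise that leaves $W_k$ free on the support of $b$, and $\zeta$ free on the support of $v$.*

*Proof.* By Cameron–Martin, the sum in Item 1 equals $\mathrm{Cov}(Y,\langle W_k,b\rangle)$. For Item 2, integrate (2.3) along $F+tv$, $t\in[0,1]$, and undo the shift $tb$. On the event considered, this costs a factor at most $e^{M+M^2}$. ∎

Take $2^k\asymp R$. For an increasing event $\mathsf A$ depending on a region of diameter $O(R)$, Item 1 gives
$$\sum_x\mu_{\mathsf A}(x)=O(R^{a/2}).\tag{2.4}$$
In particular, changing the level by $t$ changes $\mathbb P[\mathsf A]$ by $O(|t|R^{a/2})$.

### 2.4 A local cancellation

Let $\mathsf A$ be the event that two given sites, the **terminals**, are joined by a black path in a finite piece of the lattice. For a square $D$ and a random weight $Z$, put
$$\mu(Z;D)=\sum_{x\in D}\mathbb E\big[Z(x)\,\pi_\tau(\mathsf f(x))\,\mathbf 1_{x\text{ is pivotal for }\mathsf A}\big].$$
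A site on the common boundary of several dyadic squares is shared equally among them.

The next proposition is the heart of the paper. It is local, and its main error term is relative. This is what allows us to treat inhomogeneous fields.

**Proposition 2.3.** *There is an absolute constant $\delta>0$ with the following property. Let $D$ be a dyadic square with center $z$ and side in $[N^{0.8},2N^{0.8}[$. Let $\gamma,\dot\gamma$ be seed kernels with $\gamma$ positive, and put $G=\gamma*W_-$ and $\dot G=\dot\gamma*W_-$. Assume that:*

- *the disk $B(z,N)$ lies in the lattice piece and contains no terminal;*
- *on this disk, $\mathsf f=G+X_L+\ell$ for some constant $\ell$;*
- *the colours outside this disk do not depend on the noise located in $B(z,N/2)$, except through the $W_k$ with $2^k\ge N/10$.*

*Then $|\mu(\dot G;D)|\le N^{-\delta}\mu(1;D)+N^{-1000}$.*

### 2.5 Two percolation estimates

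For small $\varepsilon$ of either sign, let $Q^\varepsilon$ be the quad obtained by restricting $Q$ to $[\varepsilon,1-\varepsilon]\times[-\varepsilon,1+\varepsilon]$. It becomes easier to cross as $\varepsilon$ increases.

**Proposition 2.4.** *For all $Q$ and $u$,*
$$\lim_{\varepsilon\downarrow0}\limsup_{R\to\infty}\Big(\mathbb P[\mathrm{Cross}_u(RQ^{\varepsilon})]-\mathbb P[\mathrm{Cross}_u(RQ^{-\varepsilon})]\Big)=0.$$

**Proposition 2.5.** *Let $Q_\beta$ be the rectangle $[0,\beta]\times[0,1]$, crossed lengthwise. There are $c_a,C_a>0$ such that, for $\beta$ large,*
$$\liminf_R\mathbb P[\mathrm{Cross}_0(RQ_\beta)]\ge e^{-C_a\beta^{(1+a)/2}},\qquad\limsup_R\mathbb P[\mathrm{Cross}_0(R\exp\circ Q_\beta)]\le e^{-c_a\beta}.$$

## 3. Proofs of the main theorems

### 3.1 Proof of Möbius invariance

**Lemma 3.1.** *There is $\delta'>0$ such that the following holds. Let $f,f'$ satisfy Condition 1.1, and let $g,Q,u$ be as in Theorem 1.2. Put $u^g=|g'|^{a/2}u\circ g$ and $p_R(\varepsilon)=\mathbb P[f\in\mathrm{Cross}_{u^g}(RQ^\varepsilon)]$. Then*
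$$p_R(\varepsilon-R^{-\delta'})-R^{-\delta'}\le\mathbb P[f'\in\mathrm{Cross}_u(R\,g\circ Q^\varepsilon)]\le p_R(\varepsilon+R^{-\delta'})+R^{-\delta'}.$$
*This holds uniformly in small $\varepsilon$, and uniformly over the dilations $g$ of ratio in $[1,2]$ when $u^g$ is fixed.*

*Proof.* We write the proof for $\varepsilon=0$. Multiplying a field by a positive function does not change its sign. Hence the middle event is $\mathrm{Cross}_{u^g}(RQ)$ for the field $f'^g$. Apply Proposition 2.1 to $f$ with the identity and to $f'$ with $g$. This gives two fields $G$ and $G'$, which we build from independent noises.

*Step 1: removing the boundary.* Let $w=R^{-0.1}$. Choose a smooth $\Upsilon:\mathbb R^2\to[-1,1]$ with gradient $O(1/w)$ such that:

- $\Upsilon\ge0$ on $[-3w,1+3w]\times[0,1]$, and $\Upsilon\le0$ on $[0,1]\times\mathbb R$;
- $\Upsilon=1$ on $([-3w,-w]\cup[1+w,1+3w])\times[0,1]$;
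- $\Upsilon=-1$ outside $[-4w,1+4w]\times[-w,1+w]$.

On the sites of $RQ([-5w,1+5w]^2)$, define
$$\mathsf f_t=G_t+X_L+h,\qquad G_t=\cos t\,G+\sin t\,G',\qquad h(x)=R^a\,\Upsilon(Q^{-1}(x/R))+R^{-a/2}u^g(x/R).$$
The terminals are the sites closest to $RQ(-2w,\frac12)$ and $RQ(1+2w,\frac12)$. Let $P(t)$ be the probability of $\mathsf A$ for the field $\mathsf f_t$.

Outside an event of probability $R^{-100}$, we have $|G_t+X_L+\tau\zeta|\le\log R$ everywhere. Sites where $\Upsilon=\pm1$ then have the corresponding colour. So $\mathsf A$ is implied by a crossing of $RQ^{-2w}$, and it implies a crossing of $RQ^{2w}$.

By (2.4), the error in Proposition 2.1 costs $O(N^{-1/1000}R^{a/2})$. It therefore suffices to show that $|P'(t)|$ is at most a negative power of $R$.

*Step 2: freezing the coefficients.* By (2.3), $P'(t)=\sum_D\mu(\dot G_t;D)$, where $\dot G_t=\partial_tG_t$ and $D$ runs over dyadic squares as in Proposition 2.3. Squares within distance $2N$ of a terminal or of the boundary of the domain contribute $O(R^{-10})$, because $|h|\ge R^a/2$ there.

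Let $D$ be any other square, with center $z$. On $B(z,N)$, replace the kernels $\gamma_x,\gamma'_x$ by $\gamma_z,\gamma'_z$ and replace $h$ by $h(z)$. Denote the resulting objects with a tilde. They satisfy the assumptions of Proposition 2.3.

Outside an event of probability $R^{-100}$, both $|\mathsf f_t-\tilde{\mathsf f}_t|$ and $|\dot G_t-\tilde{\dot G}_t|$ are at most $R^{-0.4}$ on the disk. The disk has $O(N^4)$ sites. Conditionally on all the noise except $\zeta$, passing from $\mathsf f_t$ to $\tilde{\mathsf f}_t$ thus amounts to a shift of $\zeta$ of norm $O(R^{-0.37})$. This changes $\pi_\tau(\mathsf f_t(x))$, and the conditional probability that $x$ is pivotal, by a factor $1+O(R^{-0.3})$, up to an additive error $R^{-100}$. Consequently
$$|\mu(\dot G_t;D)|\le|\tilde\mu(\tilde{\dot G}_t;D)|+R^{-0.2}\tilde\mu(1;D)+R^{-10}\le 2(N^{-\delta}+R^{-0.2})\,\mu(1;D)+R^{-9}.$$

Summing over $D$ and using (2.4), we get $|P'(t)|=O\big((N^{-\delta}+R^{-0.2})R^{a/2}\big)$. This is a negative power of $R$ if $a_0$ is small. ∎

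*Proof of Theorem 1.2.* Let $p_R(\varepsilon)=\mathbb P[\mathrm{Cross}_u(RQ^\varepsilon)]$. Applied to dilations, Lemma 3.1 compares $p_{R'}$ with $p_R$ for $R\le R'\le2R$. The errors are summable along dyadic scales, so
$$\limsup_Rp_R(\varepsilon)\le\liminf_Rp_R(\varepsilon')\qquad\text{whenever }\varepsilon<\varepsilon'.$$
By Proposition 2.4, $p_R(0)$ converges. Applying Lemma 3.1 and Proposition 2.4 with general $f'$ and $g$ then shows that the limit does not depend on the field and is Möbius covariant. ∎

### 3.2 Proof that there is no other conformal symmetry

*Proof of Theorem 1.3.* Suppose that $\psi$ is not Möbius. Then its Schwarzian derivative is non-zero at some point. After composing with Möbius maps on both sides, we may assume that $\psi(z)=z+c_0z^3+O(z^4)$ near $0$, with $c_0\neq0$.

For small $\epsilon\in\mathbb C$, conjugate $z\mapsto\psi(\epsilon z)/\epsilon$ by $z\mapsto1/(z-w)$. This gives a map
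$$z\longmapsto z-\frac{c_0\,\epsilon^2}{z-w}+O(\epsilon^3),\tag{3.1}$$
where the error is uniform on compact subsets of $\mathbb C\setminus\{w\}$. By Theorem 1.2, this map preserves $\Phi_a$ on the quads contained in such a compact set, once $\epsilon$ is small.

Consider the maps $\psi_s(z)=(e^{sz}-1)/s$ for $s\in[0,1]$, with $\psi_0$ the identity. They are injective near $Q_\beta$, and they are generated by vector fields $v_s$ that are holomorphic near $\psi_s\circ Q_\beta$.

On each short time interval, Cauchy's formula approximates $v_s$ uniformly, on a fixed neighbourhood of the moving quad, by a finite sum $\sum_jc_j/(z-w_j)$. Euler's scheme then approximates $\psi_1$, uniformly near $Q_\beta$, by compositions of maps of the form (3.1).

The corresponding images of $Q_\beta$ all have $\Phi_a$-value $\Phi_a(Q_\beta)$. For each $\varepsilon>0$, their crossing events are eventually sandwiched between those of $(\psi_1\circ Q_\beta)^{\pm\varepsilon}$. By Proposition 2.4,
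$$\Phi_a(Q_\beta)=\Phi_a(\psi_1\circ Q_\beta)=\Phi_a(\exp\circ Q_\beta).$$
For large $\beta$, this contradicts Proposition 2.5. ∎

## 4. Percolation arguments

In Sections 4 and 5 we fix a positive seed kernel $\gamma$, and we consider scales $L\le2^k\le N^{200}$. We write
$$F_k=\gamma*W_-+\varphi_{k_0}+\dots+\varphi_k+\tau\zeta,\qquad h_k=\sum_{j>k}\varphi_j,\qquad\mathrm{Ann}(z,k)=B(z,8\cdot2^k)\setminus B(z,4\cdot2^k),$$
and $F_\infty=F_k+h_k$.

### 4.1 The large scales are almost constant

Given $\Lambda\ge8$, define
$$\mathrm{reg}_k(z)=\inf\{\|b\|_2:\ S_kb-h_k\text{ is constant on }B(z,\Lambda2^k)\}.$$
The oscillation of $h_k$ on this disk is at most $C\sigma_k\,\mathrm{reg}_k(z)$.

**Lemma 4.1.** *For distinct $k_1,\dots,k_n$ and arbitrary $z_1,\dots,z_n$,*
$$\mathbb E\exp\Big(\sum_i\mathrm{reg}_{k_i}(z_i)\Big)\le e^{C(\Lambda)n}.$$
*The same holds if the sums defining the $h_k$ are truncated.*

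*Proof.* Let $Z_{k,j}$ be the same seminorm evaluated on $\varphi_j$, for $j>k$. We first show that
$$\mathbb EZ_{k,j}^2\le C(\Lambda)2^{-(j-k)}.$$
By scaling we may take $k=0$.

The spectral density of $\varphi_j$ is $\varrho_j(\xi)=\int_{2^j}^{2^{j+1}}s^{1-a}|\hat q(s\xi)|^2ds$. By (2.1), $\varrho_j\le C4^j(1+2^j|\xi|)^{-3}\varrho_0$.

Apply to $\varphi_j$ the Fourier multiplier $\theta(\xi,s)=s^{(1-a)/2}\hat q(s\xi)/\varrho_0(\xi)$. This gives a field $b(y,s)$ with $S_0b=\varphi_j$. Subtracting $\theta(0,s)\varphi_j(z)$ from $b$ changes $S_0b$ by a constant.

Now $\int_1^2\theta^2ds=1/\varrho_0$, and $\theta$ is Lipschitz on $\{|\xi|\le1\}$. Hence, for $|y-z|\le\Lambda+1$,
$$\mathbb E\int_1^2|b(y,s)-\theta(0,s)\varphi_j(z)|^2ds\le C(\Lambda)\int\min(1,|\xi|^2)\frac{\varrho_j}{\varrho_0}\,d\xi\le C(\Lambda)2^{-j}.$$
Only these values of $y$ matter on $B(z,\Lambda)$, which proves the claim.

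The variables $Y_j=\sum_{i:\,k_i<j}Z_{k_i,j}$, where the $i$-th term is taken at $z_i$, are independent Gaussian seminorms. Their $L^2$ norms are bounded by $C(\Lambda)$ and sum to at most $C(\Lambda)n$. Gaussian concentration gives $\mathbb Ee^{Y_j}\le e^{C(\Lambda)\|Y_j\|_2}$, and the lemma follows. ∎

**Remark 4.2** (independence across scales). Take annuli $\mathrm{Ann}(z_i,k_i)$ with $k_{i+1}\le k_i-4$, where each $z_i$ is within distance $2^{k_i}$ of a common point. Let $\mathcal W_i$ be the noise of scale at most $k_i$ located within distance $2^{k_i}$ of the $i$-th annulus.

The $\mathcal W_i$ are disjoint, and $\mathcal W_i$ determines $F_{k_i}$ on the $i$-th annulus. None of them affects $h_{k_j}$ on $B(z_j,8\cdot2^{k_j})$, for any $j$. Conditionally on the rest of the noise, the annuli are thus independent.

Moreover, by Lemma 4.1, at least $n/2$ of them satisfy $\mathrm{reg}\le M$, except with probability $e^{Cn-Mn/2}$.

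### 4.2 Arm events

**Lemma 4.3.**

1. *For each $M\ge0$, the field $F_k-M\sigma_k$ has a black circuit in $\mathrm{Ann}(z,k)$ with probability at least $c(M)>0$.*
2. *There is $\eta>0$ such that, for $K\le\infty$, $\ell\in\mathbb R$ and $L\le r\le r'\le\min(2^{K+3},N^{200})$, both colours of $F_K+\ell$ cross $B(z,r')\setminus B(z,r)$ with probability at most $C(r/r')^\eta$.*
3. *For $F_\infty$, a black path crosses this annulus with probability at most $C_a(r/r')^{c_a}$.*

*Proof.* We use the theorem of Köhler-Schindler and Tassion [KT]. It states that, for a positively associated bond percolation invariant under the symmetries of $\mathbb Z^2$, the probability of crossing a rectangle in the long direction is at least a universal increasing homeomorphism, depending on the aspect ratio, of the probability of crossing it in the short direction.

Declare an edge of $\tau\mathbb Z^2$ open if the continuous part of $F_k$ exceeds $-\sigma_k$ along it. This model is invariant, and it is positively associated by [Pi]. With probability tending to $1$, both $\tau\zeta$ and the oscillation of the field on lattice cells are much smaller than $\sigma_k$. By self-duality, squares of side of order $2^k$ are therefore crossed with probability at least $1/3$.

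It follows from [KT] and positive association that $F_k+2\sigma_k$ has a black circuit with probability at least $c$. Item 1 follows from (2.2), applied to a bump at scale $k$.

For Item 2, apply Remark 4.2 to $n\asymp\log(r'/r)$ concentric annuli. If $\mathrm{reg}\le M$, then $F_K+\ell-F_{k_i}$ is within $CM\sigma_{k_i}$ of a constant on the $i$-th annulus. According to the sign of this constant, Item 1 gives a black or a white circuit with conditional probability at least $c(CM)$. Taking $M$ large and fixed gives the bound.

For Item 3, the argument of Lemma 4.1 also gives $\mathbb E\exp\sum_i|h_{k_i}(z)|/\sigma_{k_i}\le e^{C_an}$, because $\sum_{j>k}\sigma_j\le C_a\sigma_k$. So the constant itself is $O_a(\sigma_{k_i})$ at most scales, and we can ask for white circuits. ∎

### 4.3 Tightness of the crossing levels

Among the paths that cross $\mathrm{Ann}(z,k)$, let $T_+$ be the largest value of $\min F_k$ along a path, and let $T_-$ be the smallest value of $\max F_k$. By duality, the annulus contains a circuit on which $F_k\le T_+$, and a circuit on which $F_k\ge T_-$.

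**Lemma 4.4.** *If $2^k\ge N^{1/2}$, then $\mathbb ET_\pm^2\le C\sigma_k^2$.*

*Proof.* Let $\Delta=(T_+-T_-)_+$. For $\ell\in\mathbb R$, put
$$U_\ell=\mathbf 1_{T_-<\ell<T_+},\qquad V_\ell=\min(T_+-\ell,\ \ell-T_-)_+.$$
Cut each $W_j$ into square blocks of side $2^j$, and cut $(W_-,\zeta)$ into blocks of side $L$. The two-function OSSS inequality [OSSS, §3.3] states that
$$|\mathrm{Cov}(U_\ell,V_\ell)|\le\sum_B\delta_B\,\mathbb E|V_\ell-V_\ell^{(B)}|.$$
Here $V_\ell^{(B)}$ is obtained by resampling the block $B$, and $\delta_B$ is the probability that a given randomized algorithm computing $U_\ell$ reads $B$.

We have $U_\ell=1$ if and only if an interface of $F_k-\ell$ crosses the annulus. To decide this, choose a concentric circle with uniformly random radius, and follow all the interfaces that meet it. A block of side $2^j$ is read only if it lies within $C2^{(j+k)/2}$ of the circle, or if both colours go from distance $C2^j$ to that distance. By Lemma 4.3, $\delta_B\le C2^{-(k-j)\eta/2}$.

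Almost surely, $T_\pm$ is the value of $F_k$ at a single site. So the gradient of $V_\ell$ vanishes when $U_\ell=0$. Otherwise it involves only $O(1)$ blocks of $W_j$, and its norm there is at most $C\sigma_j$. For $(W_-,\zeta)$, replace $\sigma_j$ by $C_f+1$. The Gaussian $L^1$ Poincaré inequality $\mathbb E|V-V^{(B)}|\le C\,\mathbb E\|\nabla_BV\|$ now gives, for $a\le\eta/4$,
$$\mathrm{Cov}(U_\ell,V_\ell)\le C\Big(\sum_{j\le k}\sigma_j2^{-(k-j)\eta/2}+(C_f+1)(L2^{-k})^{\eta/2}\Big)\mathbb EU_\ell\le C\sigma_k\,\mathbb EU_\ell.$$

The left-hand side equals $\mathbb P[U_\ell=0]\,\mathbb EV_\ell$, and $\mathbb P[U_\ell=0]\ge c$ by Lemma 4.3. Integrating over $\ell$ gives $\mathbb E\Delta^2\le C\sigma_k\mathbb E\Delta$. Hence $\|\Delta\|_2\le C\sigma_k$.

Now translate the annulus by $6\cdot2^k$, and use primes for the translate. Every circuit of one annulus meets every circuit of the other. So $T_-\le T_+'$ and $T_-'\le T_+$, which gives $|T_+-T'_+|\le\Delta+\Delta'$. After three translations we reach an independent copy of $T_+$, so $\mathrm{Var}(T_+)\le C\sigma_k^2$.

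Finally, $T_-$ has the law of $-T_+$. Therefore $0\le2\,\mathbb ET_+\le\mathbb E\Delta$. ∎

A **black net along a connected set $\Gamma$, at resolution $e=2^j$**, is a connected black set within distance $20e$ of $\Gamma$ that meets every path of diameter at least $50e$ passing within distance $e$ of $\Gamma$. White nets are defined in the same way.

Suppose that all the annuli $\mathrm{Ann}(w,j)$, with $w\in e\mathbb Z^2$ within distance $10e$ of $\Gamma$, contain black circuits. Then the union of these circuits is a black net. Lemma 4.4 at scale $k-m$, together with a bound on $F_k-F_{k-m}$, thus yields the following.

**Corollary 4.5.** *Given $\Lambda$, $m$ and $\epsilon>0$, there is $M$ such that the following holds with probability at least $1-\epsilon$, provided $2^{k-m}\ge N^{1/2}$. Along every connected set in $B(\Lambda2^k)$, the field $F_k+M\sigma_k$ has a black net and the field $F_k-M\sigma_k$ has a white net, at resolution $2^{k-m}$.*

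*Proof of Proposition 2.5.* By Proposition 2.1 and (2.4), we may work with $F_\infty$. The upper bound is Item 3 of Lemma 4.3.

For the lower bound, take $2^k\approx R/100$. By Lemma 4.4 and the bound $\mathbb E\sup_{\mathrm{Ann}(z,k)}h_k^2\le C_a\sigma_k^2$, the field $F_\infty+tR^{-a/2}$ has a black circuit in a given annulus with probability at least $1-C_a/t^2$. By positive association, for large $t$ it crosses $RQ_\beta$ with probability at least $e^{-C_a\beta/t^2}$.

On the rectangle, the constant $tR^{-a/2}$ is a bump at a scale $2^j\asymp\beta R$, with norm at most $Ct\beta^{a/2}$. We conclude by (2.2), with $t=\beta^{(1-a)/4}$. ∎

## 5. Counting clusters

### 5.1 Distinct clusters rarely come close

Let $F=F_K+\ell$, and let $\rho=2^k\le\min(2^K,N^{200})$. We use the following notation.

- A **source** is a cluster of the annulus $B(z,8\rho)\setminus B(z,7\rho)$ that crosses it. Let $I$ be the number of sources.
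- For a disk $\beta$, let $m(\beta)$ be the number of clusters of $B(z,8\rho)$ that meet both $\beta$ and $\partial B(z,8\rho)$.
- Put $\mathrm{Cl}(z,\rho)=m(B(z,\rho))$.

**Lemma 5.1.** *Let $\varepsilon$ be small, with $\varepsilon\rho\ge N^{1/2}$. There is a random family $\mathcal B$ of disks such that:*

1. *With probability at least $1-C\varepsilon$, every disk of radius $\varepsilon\rho$ centered in $B(z,2\rho)$ is contained in a disk of $\mathcal B$.*
2. *The variable $\Xi=\sum_{\beta\in\mathcal B}\frac{\mathrm{radius}(\beta)}{\rho}(m(\beta)-1)_+$ satisfies $\mathbb E[\Xi\,\mathbf 1_{I\le t}]\le Ct\varepsilon^{1/4}$.*

*Proof.* Let $\varepsilon\rho\le2^j\le\sqrt\varepsilon\rho$ and $w\in2^j\mathbb Z^2\cap B(z,3\rho)$. Let $S_jb$ be the bump of the indicator of the $2^{j-1}$-neighbourhood of $\mathrm{Ann}(w,j)$. We put $B(w,4\cdot2^j)$ in $\mathcal B$ if
$$|T_\pm|\le M\sigma_j\ \text{ for }\mathrm{Ann}(w,j),\qquad\mathrm{reg}_j(w)\le M,\qquad|\langle W_j,b\rangle|\le M.$$
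By Lemma 4.4 and Remark 4.2, if $M$ is large and fixed, then near a given point these conditions fail at every scale $j$ with probability at most $C\varepsilon^3$. A union bound gives Item 1.

Condition on the noise that has scale larger than $k$ or is located outside $B(z,6\rho)$. This determines the sources. Let $-Y$ be the number of clusters of $B(z,8\rho)$ that contain a source. Then $Y$ is non-decreasing in the colours of $B(z,6\rho)$, and $|Y|\le I$. By Item 1 of Lemma 2.2 at scale $k$,
$$\sum_{x\in B(z,4\rho)}\mu_Y(x)\le CI/\sigma_k.$$

Let $\beta=B(w,4\cdot2^j)\in\mathcal B$ with $m(\beta)\ge2$. Since $F$ has a black crossing of $\mathrm{Ann}(w,j)$, the field $F-F_j$ is at least $-CM\sigma_j$ on this annulus. So adding $C'M\,S_jb$ creates a black circuit there, and increases $Y$ by at least $m(\beta)-1$.

By Item 2 of Lemma 2.2, the conditional expectation of the sum of $(m(\beta)-1)_+$ over the disks of $\mathcal B$ of scale $j$ is at most $CI\sigma_j/\sigma_k$. Item 2 follows, because $\sum_j(2^j/\rho)^{1-a/2}\le C\varepsilon^{1/4}$. ∎

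**Lemma 5.2.** *If $\rho\ge N^{0.6}$, then $\mathbb P[\mathrm{Cl}(z,\rho)>t]\le Ct^{-1/400}$.*

*Proof.* On the event of Item 1 above, each concentric circle with radius in $[\rho,2\rho]$ is covered by $C/\varepsilon$ disks of $\mathcal B$. Every cluster counted by $\mathrm{Cl}$ meets one of these disks. Averaging over the radius gives $\mathrm{Cl}\le C/\varepsilon+2\Xi$.

Each source meets $\partial B(z,7.5\rho)$. Hence $I\le\sum_{i\le n_0}\mathrm{Cl}(z_i,\rho/32)$ for an absolute number $n_0$ of points $z_i$.

Let $p(\rho,t)=\sup_z\mathbb P[\mathrm{Cl}(z,\rho)>t]$, and take $\varepsilon=t^{-1/100}$. For every $J\ge1$ and all large $t$,
$$p(\rho,t)\le n_0\,p(\rho/32,Jt)+Cn_0J\,t^{-1/400}.$$
We iterate until $J^it>\rho^6$. This exceeds the number of sites, so the remaining term vanishes.

If $J$ is a large constant, then all the scales used are at least $\rho^{0.9}\ge N^{1/2}$, as Lemma 5.1 requires. We also have $J^{1/400}\ge2n_0$, so the errors form a geometric series. ∎

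Say that $w$ is an **$(e,d)$-contact** if two distinct clusters of $B(w,d)$ meet both $B(w,e)$ and $\partial B(w,d)$.

**Lemma 5.3.** *Fix $\Lambda$ and $M$. Let $N^{0.65}\le2^k\le N$, and take $2^k$ as the unit of length. Let $F=F_k+h$, where $h$ is deterministic and $S_kb-h$ is constant on $B(\Lambda)$ for some $b$ with $\|b\|_2\le M$. Uniformly in these data:*

1. *The number of clusters of a fixed annulus in $B(\Lambda)$ that cross it is tight.*
2. *Given $d,\epsilon>0$, there is $e>0$ such that, with probability at least $1-\epsilon$, the $(e,d)$-contacts in $B(\Lambda-d)$ can be covered by disks whose radii sum to at most $1$.*

*Proof.* By (2.2), we may assume that $h$ is constant. Item 1 follows from Lemma 5.2 by covering the middle circle of the annulus with small disks.

For Item 2, cover the region by finitely many disks $B(z,\rho)$ with $\rho\le\min(1,d/9)$, and take $e=\varepsilon\rho$. On the event of Item 1 of Lemma 5.1, every contact in $B(z,\rho)$ lies in a disk of $\mathcal B$ with $m\ge2$. The radii of these disks sum to at most $\rho\,\Xi$. Since $I$ is tight, $\Xi\to0$ in probability as $\varepsilon\to0$. ∎

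### 5.2 A ring with only two black crossings

Let $k$ be as in Lemma 5.3. We measure lengths in units of $2^k$ and fields in units of $\sigma_k$. Put $\mathsf p(x)=x_1x_2/\Lambda$. Being harmonic, $\mathsf p$ is equal to its own bump.

Let $H_1^+,H_2^+$ be the two segments of $\{x_1=x_2\}$ on which $1.5\Lambda\le|x|\le2.5\Lambda$. Let $H_1^-,H_2^-$ be the corresponding segments of $\{x_1=-x_2\}$.

Let $\mathcal U$ be the event that the colouring given by $F_k+\mathsf p$ satisfies the two following properties.

- (U1) Along each half-diagonal, between radii $\Lambda/10$ and $5\Lambda$, there is a net at resolution $1$ whose colour is given by the sign of $\mathsf p$.
- (U2) Every black crossing of the ring $B(3\Lambda)\setminus B(\Lambda)$ is connected inside the ring to $H_1^+\cup H_2^+$.

**Lemma 5.4.** *If $\Lambda$ is large, then $\mathbb P[\mathcal U]\ge0.99$.*

*Proof.* Property (U1) involves $O(\Lambda)$ annuli. By Lemma 4.4, each of them fails with probability $O(\Lambda^{-2})$.

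Assume (U1), and consider a black crossing that violates (U2). Between radii $1.1\Lambda$ and $2.9\Lambda$ it avoids the diagonals. By symmetry, we may assume that it stays in $\{|x_2|<x_1\}$ there. It then meets each segment $\{x_1=s,\ |x_2|\le s\}$ with $s\in[1.2\Lambda,1.7\Lambda]$.

Fix a large $w$, and choose $s_0,\dots,s_n$ in this interval, spaced by $10w$, with $n\asymp\Lambda/w$. Let $v_i=S_kb_i$ be $M$ times the bump of the indicator of $B((s_i,0),4w)$. Say that $i$ is regular if:

- the segment at $s_i$ has a black net along its part $x_2\ge w$, and a white net along its part $x_2\le-w$;
- adding $v_i$ creates a black net along $\partial B((s_i,0),2w)$;
- $|\langle W_k,b_i\rangle|\le M^2$.

By Lemma 4.4, the first condition fails with probability at most $C\sum_{y\ge w/2}y^{-2}\le C/w$. By Corollary 4.5, the same bound holds for the other two if $M=M(w)$ is large. So, except with probability $C/w$, the index $0$ and at least half of the other indices are regular.

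If $i$ is regular, then the crossing passes through $B((s_i,0),w)$, and adding $v_i$ connects it to $H_1^+\cup H_2^+$. Taking $i=0$, we see that it contains a crossing cluster $\mathcal S$ of the annulus $B((s_0,0),4w)\setminus B((s_0,0),2w)$. By Lemma 5.3, the number $I'$ of such clusters is tight, uniformly in $\Lambda$.

Condition on the noise outside the disks $B((s_i,0),4w+2)$, $i\ge1$. For each $\mathcal S$, apply Lemma 2.2 to the event that $\mathcal S$ is connected to $H_1^+\cup H_2^+$ in the ring. The expected number of regular $i$ such that adding $v_i$ switches this event on is at most
$$C(w)\Big\|\sum_ib_i\Big\|_2\le C(w)\sqrt n.$$
For the cluster $\mathcal S$ found above, this number is at least $n/2$. The probability of a violation is thus at most
$$C/w+\mathbb P[I'>t]+C(w)\,t/\sqrt n.$$
We choose $w$, then $t$, then $\Lambda$. ∎

On $\mathcal U$, **for any colouring of $B(\Lambda)$**, exactly one of the following holds in $B(3\Lambda)$: either $H_1^+$ and $H_2^+$ are joined by a black path, or $H_1^-$ and $H_2^-$ are joined by a white path. We call the corresponding colour the **status**.

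Indeed, the two cases exclude each other by (U1) and planarity. If the second one fails, then by duality a black path across $B(3\Lambda)$ separates the two white nets. This path must enter $B(\Lambda)$, so it contains a crossing of the ring on each side of the white nets. By (U2), the first case holds.

### 5.3 Proof of Proposition 2.4

By Proposition 2.1 and (2.4), we may work with $F_\infty$. We may also take $u=0$. Indeed, $R^{-a/2}u(\cdot/R)$ is within $\epsilon R^{-a/2}$ of a bump of norm $C(\epsilon)$, so (2.4) and (2.2) apply.

We pass from $Q^{-\varepsilon}$ to $Q^\varepsilon$ through the restriction $Q'$ of $Q$ to $[\varepsilon,1-\varepsilon]^2$. The two steps are exchanged by duality, so it suffices to bound the probability that $RQ^\varepsilon$ is crossed while $RQ'$ is not. In this proof, lengths are in units of $R$, and constants may depend on $Q$.

On this event, a white path crosses $Q'$ vertically. It lies on one side of the black crossing of $Q^\varepsilon$, say below it. Let $x$ be its upper endpoint. The black crossing passes within $C\varepsilon$ of $x$. By Lemma 4.3, the probability that this happens within distance $d$ of a corner is at most $Cd^\eta$.

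Away from the corners, cover the top side by finitely many disks $B(z,d')$, with $d'$ so small that the side is a graph in $B(z,100d')$. We measure heights from this graph. If $x\in B(z,d')$, then the following event $E$ holds: some white cluster of $B(z,20d')$ reaches the boundary of this disk, stays below height $C\varepsilon$, and contains a point of $B(z,d')$ above height $-C\varepsilon$.

Consider $n\asymp d'/\varepsilon$ lattice translates of $E$ in the vertical direction of the graph, spaced by about $3C\varepsilon$ and all of size less than $d'$. Distinct translates that occur produce distinct white clusters of $B(z,16d')$, because the maximal heights of these clusters differ. Each of these clusters meets $B(z,2d')$ and $\partial B(z,16d')$.

Hence $\mathbb P[E]\le\mathbb E[\min(n,\mathrm{Cl}(z,2d'))]/n$, which tends to $0$ with $\varepsilon$ by Lemma 5.2. Finally, let $d\to0$. ∎

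## 6. A local exchange of colours: the proof of Proposition 2.3

Fix a power of two $\Lambda$ as in Lemma 5.4, and an integer $m$ with $2^m\ge1000\Lambda$. Let $D_1$ be the square of Proposition 2.3, and write its side as $\Lambda2^{k_1}$. Put
$$k_j=k_1-(j-1)m,\qquad n=\lfloor\log_2N/(20m)\rfloor.$$
For $j\le n$, a **square of generation $j$** is a dyadic subsquare of $D_1$ with side $\Lambda2^{k_j}$.

When we work with one such square $D$, we write $k=k_j$, we put the origin at its center, and we use $2^k$ and $\sigma_k$ as units. On $B(300\Lambda)$ we have $F=F_k+h$, with $h=h_k+\ell$. Let $b$ be the element of minimal norm such that $S_kb=h$ on this disk. It exists almost surely by Lemma 4.1, and it depends only on scales larger than $k$.

A bounded variable is **exterior to $D$** if it does not depend on the noise of scale at most $k$ located in $B(301\Lambda)$.

### 6.1 The involution

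Let $\iota(x_1,x_2)=(x_1,-x_2)$. Let $\Theta_0$ act on the noise of scale at most $k$ located in $B(4\Lambda)$, by reflecting it through $\iota$ and changing its sign. Let $\Theta$ be the same operation, applied to $W_k+b$ instead of $W_k$.

Thus $\Theta$ is $\Theta_0$ followed by a shift of $W_k$ by $b'=(\Theta_0b-b)\mathbf 1_{B(4\Lambda)}$. It is an involution. On $B(4\Lambda-1)$, it replaces $\mathsf f$, $F$ and $\dot G$ by their reflections with the opposite sign.

The image of $\mathbb P$ under $\Theta$ has density $\mathsf w=\exp(\langle W_k,b'\rangle-\|b'\|_2^2/2)$. Hence the measure $\min(1,\mathsf w)\,d\mathbb P$ is $\Theta$-invariant.

For a colouring $\mathsf c$ of $B(\Lambda)$, let $\mathsf c^*$ be its reflection with the colours exchanged. Let $\mathcal R$ be the set of noise configurations $\omega$ such that, for every $\mathsf c$, the event $\mathsf A$ holds for exactly one of the following two colourings:

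- the colouring given by $\omega$ outside $B(\Lambda)$, and by $\mathsf c$ inside;
- the colouring given by $\Theta\omega$ outside $B(\Lambda)$, and by $\mathsf c^*$ inside.

The set $\mathcal R$ is $\Theta$-invariant. Define $\alpha_D=\mathbf 1_{\mathcal R}\min(1,\mathsf w)$. It does not depend on the noise of scale less than $k$ located in $B(\Lambda-1)$. So it is exterior to all squares of later generations inside $D$.

**Lemma 6.1.** *If $Z$ is exterior to $D$, then $\mu(Z\alpha_D\dot G;D)=0$.*

*Proof.* On $\mathcal R$, a site $x\in D$ is pivotal for $\omega$ if and only if $\iota x$ is pivotal for $\Theta\omega$. The measure $Z\alpha_D\,d\mathbb P$ is $\Theta$-invariant, $\pi_\tau$ is even, and $\dot G$ changes sign. So the terms indexed by $x$ and $\iota x$ cancel. ∎

### 6.2 Good squares

It remains to show that $\alpha_D$ carries a fixed proportion of the pivotal weight, for most generations. Let $\mathcal G$ be generated by the noise that has scale larger than $k$ or is located outside $B(50\Lambda)$. We choose constants $M$, $d$, $e$, $e'$ and $M_1$ in this order, with $e'\ll e\ll d\le1$.

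Let $\mathcal C$ be a circle centered at $0$ with radius in $[120\Lambda,180\Lambda]$. Let $z_1,z_2\in\mathcal C$ with $|z_1-z_2|\ge d$. A **pattern** for $(\mathcal C,z_1,z_2)$ consists of a concentric circle $\mathcal C'$ inside $\mathcal C$, at distance less than $e/8$ from it, and of four disjoint, connected, piecewise smooth sets $\Gamma_1^\pm,\Gamma_2^\pm$ such that:

- $\Gamma_i^+$ contains a circle surrounding $z_i$, and lies in the union of $B(z_i,e/4)$ and the open disk bounded by $\mathcal C'$;
- $\Gamma_1^-$ and $\Gamma_2^-$ lie in the closed disk bounded by $\mathcal C'$, and each contains one of the two arcs of $\mathcal C'\setminus\bigcup_iB(z_i,e/2)$;
- inside $B(6\Lambda)$, the set $\Gamma_i^\pm$ is the part of the half-diagonal through $H_i^\pm$ between radii $4.2\Lambda$ and $6\Lambda$.

Up to relabelling, patterns exist, and a pattern can be chosen to remain valid under small changes of $(\mathcal C,z_1,z_2)$. By compactness, a finite family of patterns suffices for all triples.

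Choose $e'$ to be a power of two, much smaller than all the gaps in these patterns. For a pattern $\Gamma$, let $b_\Gamma$ be the shift of the noise, at the scale of length $e'$, whose bump equals $\pm1$ within distance $20e'$ of $\Gamma^\pm_1\cup\Gamma_2^\pm$ and vanishes at distance more than $22e'$.

Let $\mathcal E$ be the event that the conclusion of Corollary 4.5 holds in $B(299\Lambda)$, at resolution $e'$ and with constant $M_1$, and that $|\langle W,b_\Gamma\rangle|\le M_1$ for all our patterns. We say that $D$ is **good** if:

- (G1) $\mathrm{reg}_k(0)\le M$, where $\mathrm{reg}$ is defined with the radius $300\Lambda$;
- (G2) some circle $\mathcal C$ as above contains no $(d,\Lambda)$-contact and no $(e,d/4)$-contact;
- (G3) $\mathbb P[\mathcal E\mid\mathcal G]\ge0.9$.

Goodness is $\mathcal G$-measurable. It is therefore exterior to all squares of later generations inside $D$.

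**Lemma 6.2.** *The constants can be chosen so that, for every nested sequence $D_1\supset\dots\supset D_n$, fewer than $n/2$ of the squares are good with probability at most $N^{-2000}$.*

*Proof.* Recall that $n\asymp\log N$. By Lemma 4.1, if $M$ is large, then (G1) fails for $n/4$ of the squares with probability at most $N^{-2001}$.

For each $j$, let $\mathcal W_j$ be the noise of scale at most $k_j$ located in the annulus $B(301\Lambda)\setminus B(50\Lambda)$ attached to $D_j$. As in Remark 4.2, conditionally on the rest of the noise, the fields $h$ are known and the events "(G2) and (G3)" are independent for different $j$.

Given (G1), Lemma 5.3 makes the failure probability of (G2) as small as we like: we first choose $d$, and then $e$. Corollary 4.5 and Markov's inequality do the same for (G3), by the choice of $M_1$. A binomial bound concludes the proof. ∎

### 6.3 The surgery

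**Lemma 6.3.** *There is $c_*>0$ such that, for every $Z\ge0$ exterior to $D$,*
$$\mu(Z\alpha_D;D)\ge c_*\,\mu(Z\mathbf 1_{D\text{ good}};D).$$

*Proof.* Let $\mathcal P\in\mathcal G$ be the event that both terminals are connected to $\partial B(100\Lambda)$, but are not connected to each other outside $B(100\Lambda)$. If $\mathcal P$ fails, then no site of $D$ is pivotal. By Item 1 of Lemma 2.2, applied conditionally on $\mathcal G$,
$$\mu(Z\mathbf 1_{\rm good};D)\le C\,\mathbb E[Z\mathbf 1_{\rm good}\mathbf 1_{\mathcal P}].\tag{6.1}$$

*Step 1: choosing a pattern.* Assume that $D$ is good and that $\mathcal P$ holds. Then the annulus $B(200\Lambda)\setminus B(100\Lambda)$ has no monochromatic circuit. Since $\mathcal E$ has positive conditional probability, $h$ can neither exceed $M_1$ everywhere on $B(300\Lambda)$ nor stay below $-M_1$ there. Together with (G1), this gives $\|b\|_2\le C$.

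Take the circle $\mathcal C$ given by (G2). Let $z_i$ be the point where a black path from the $i$-th terminal first hits $\mathcal C$. As $z_1$ is not a $(d,\Lambda)$-contact, we have $|z_1-z_2|>d$. So one of our patterns fits $(\mathcal C,z_1,z_2)$.

For each pattern $\Gamma$, let $E_\Gamma\in\mathcal G$ be the event that $D$ is good, $\mathcal P$ holds, and $\Gamma$ fits such a triple. Since there are finitely many patterns, it suffices to prove that, for each of them,
$$\mu(Z\alpha_D;D)\ge c\,\mathbb E[Z\mathbf 1_{E_\Gamma}].\tag{6.2}$$

*Step 2: shifting the noise.* Let $b_{\mathsf p}$ be the shift whose bump at scale $k$ is $\mathsf p$. Let $b_0$ be the shift whose bump at scale $k$ is that of $\mathbf 1_{B(\Lambda/3)}$. For $t\in[-1,1]$, let $\omega^t$ be the noise shifted by
$$d_t=(b_{\mathsf p}-b)\mathbf 1_{B(7\Lambda)}+M_2\,b_\Gamma+tM_2\,b_0,$$
where $M_2$ is a large constant.

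The first term turns the field into $F_k+\mathsf p$ on $B(6.5\Lambda)$. Its effect is bounded, and it vanishes outside $B(8\Lambda)$. The last term acts only inside $D$. Since $\Theta_0b_{\mathsf p}=b_{\mathsf p}$, the colouring of $\Theta\omega^t$ outside $B(\Lambda)$ is the colouring of $(\Theta_0\omega)^t$.

On $E_\Gamma$, the following events hold together with conditional probability at least $1/2$ given $\mathcal G$:

- $\omega\in\mathcal E\cap\mathcal U$ and $\Theta_0\omega\in\mathcal U$;
- the variables $\langle W,d_t\rangle$ and $\langle W_k,b'\rangle$ are bounded by a large constant.

Assume that they do. For $M_2$ large, both $\omega^t$ and $\Theta\omega^t$ then have nets of the appropriate colours along the four sets $\Gamma_i^\pm$. These nets are joined to the nets of (U1).

*Step 3: the status decides $\mathsf A$.* We claim that, for $\omega^t$ and for $\Theta\omega^t$, and for any colouring of $B(\Lambda)$, the event $\mathsf A$ holds if and only if the status is black.

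The field has not been decreased outside $\mathcal C$. So the $i$-th terminal is still connected to $z_i$, and hence to the net along $\Gamma_i^+$. A black status therefore implies $\mathsf A$.

Suppose now that the status is white, and that a black path joins the terminals. This path avoids $\Gamma_1^-$, $\Gamma_2^-$ and the white path that joins them through $B(3\Lambda)$. So whenever it enters the disk bounded by $\mathcal C'$ through $B(z_i,e)$, it must leave through the same $B(z_i,e)$.

It therefore contains a subpath that lies outside $\mathcal C'$ and outside the two disks $B(z_i,e)$, and that goes from the first terminal or $B(z_1,e)$ to the second terminal or $B(z_2,e)$. The field has not been increased in that region, so this subpath was already black in $\omega$.

Neither $z_1$ nor $z_2$ is an $(e,d/4)$-contact. Hence, in $\omega$, the subpath is connected to both terminals outside $B(100\Lambda)$. This contradicts $\mathcal P$ and proves the claim.

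The operation $\Theta$, together with $\mathsf c\mapsto\mathsf c^*$, reverses the status. So $\omega^t\in\mathcal R$, and $\alpha_D(\omega^t)\ge c$ for all $t$.

Moreover, for $t=1$, the event $\mathcal E$ provides a black net along the diagonal through the center of $D$. So $\omega^1\in\mathsf A$. In the same way, $\omega^{-1}\notin\mathsf A$.

*Step 4: conclusion.* Let $\Psi$ be the conditional probability of $\mathsf A$ given all the noise except $\zeta|_D$. Let $\mathcal J$ be the event that $\|b\|_2\le C$ and that, for all $t\in[-1,1]$, both $\alpha_D(\omega^t)$ and $e^{-\langle W,d_t\rangle-\|d_t\|_2^2/2}$ are at least a small constant. This event does not depend on $\zeta|_D$.

The variable $Z$ is not affected by the shift. By the Cameron–Martin formula and (2.3), for each $t$,
$$\mu(Z\alpha_D;D)\ge c\,\mathbb E\big[Z\mathbf 1_{\mathcal J}\,\partial_t\Psi(\omega^t)\big].$$
Integrating over $t$ gives
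$$2\,\mu(Z\alpha_D;D)\ge c\,\mathbb E\big[Z\mathbf 1_{\mathcal J}\big(\mathbf 1_{\mathsf A}(\omega^1)-\mathbf 1_{\mathsf A}(\omega^{-1})\big)\big].$$
The integrand is non-negative. By Steps 2 and 3, on $E_\Gamma$ it equals $Z$ with conditional probability at least $1/2$. This proves (6.2). ∎

*Proof of Proposition 2.3.* For $x\in D_1$, let $D_j$ be the square of generation $j$ that contains $x$, and write $\alpha_j=\alpha_{D_j}$. We have
$$1=\sum_{j\le n}\alpha_j\prod_{i<j}(1-\alpha_i)+\prod_{i\le n}(1-\alpha_i).$$
By Lemma 6.1, only the last term contributes to $\mu(\dot G;D_1)$.

Put
$$Z_j=\prod_{i\le j}(1-\alpha_i)\big(1+c_*\mathbf 1_{D_i\text{ good}}\big).$$
Then $Z_{j-1}$ is exterior to $D_j$, and $Z_j\le Z_{j-1}(1+c_*\mathbf 1_{D_j\text{ good}}-\alpha_j)$. Lemma 6.3 gives $\mu(Z_j;D_1)\le\mu(Z_{j-1};D_1)$, and therefore $\mu(Z_n;D_1)\le\mu(1;D_1)$.

The square $D_1$ has $O(N^{3.6})$ sites, and $\pi_\tau\le N$. By Lemma 6.2,
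$$\mu\Big(\prod_{i\le n}(1-\alpha_i);D_1\Big)\le(1+c_*)^{-n/2}\mu(1;D_1)+N^{-1990}.$$
Finally, $|\dot G(x)|\le\log N$ except with superpolynomially small probability. Since $c_*$ and $m$ are absolute constants and $n=\lfloor\log_2N/(20m)\rfloor$, the proposition follows. ∎

## 7. Approximation scheme: the proof of Proposition 2.1

In this section, constants may depend on $f$ and $g$. Let $L_0=N^{1/8}$ and $r=L_0^{1/12}$.

*Step 1: an exact power law at large distances.* The function $\kappa_*=\kappa-\kappa_1$ is bounded and $O(|x|^{-2})$. Let $K=\kappa-\kappa_r$.

The negative part of $\hat K$ is at most $\min(|\hat\kappa_*|,\hat\kappa_r)$. We use the first bound and Cauchy–Schwarz on $\{|\xi|\le r^{-1/2}\}$, and the second bound and the rapid decay of $\hat q$ elsewhere. This gives $\int\hat K_-=O(r^{-1/2})$.

Let $\vartheta$ be the radial function such that $\vartheta*\vartheta$ has Fourier transform $\hat K_+$. Then $X_r+\vartheta*W'$, with $W'$ an independent white noise, has the law of $f$ plus an independent field of variance $O(r^{-1/2})$.

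Since $\kappa$ is $C^2$, we have $\int(1+|\xi|^2)|\hat K|=O(1)$. We also have $\||x|^{1/2}K\|_2=O(r^{3/2})$. Let $|v|=1/L_0$. Using $|\sqrt s-\sqrt t|^2\le|s-t|$ and splitting the integral at $|\xi|=L_0^{1/4}$, we get
$$\int\vartheta^2\,|e^{iv\cdot x}-1|^2dx\le C\int|\hat K(\xi+v)-\hat K(\xi)|\,d\xi\le C\big(L_0^{1/4}L_0^{-1/2}r^{3/2}+L_0^{-1/2}\big)\le CL_0^{-1/8}.$$
Averaging over the direction of $v$ gives $\int_{|x|\ge L_0/2}\vartheta^2=O(L_0^{-1/8})$.

Let $\vartheta_0$ be a smooth radial truncation of $\vartheta$ to $B(L_0)$. Put $f^\flat=X_r+\vartheta_0*W'$, and let $\kappa^\flat$ be its covariance.

We have thus coupled $f$ with $f^\flat$ so that their difference is a sum of two Gaussian fields, each with variance $O(N^{-1/192})$ and with increments of variance $O(|x-y|^2)$. By the Dudley and Borell–TIS inequalities, $|f-f^\flat|\le N^{-1/400}$ on any fixed multiple of $B(R)$, with probability $1-O(R^{-2})$. In the same way, the oscillation of $f$ at distance $O(\tau)$, and the noise $\tau\zeta$, are at most $N^{-1/2}$.

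*Step 2: the seed kernels.* For $\lambda$ in a compact subset of $]0,\infty[$, define
$$\gamma^\lambda=\Big(\lambda^{1+a/2}\vartheta_0(\lambda\cdot),\ \big(s^{(1-a)/2}q_s\mathbf 1_{r/\lambda\le s<L}\big)_s\Big).$$
This is a seed kernel. It satisfies
$$\gamma^\lambda*\gamma^\lambda=\lambda^a\kappa^\flat(\lambda\cdot)-\kappa_L,\qquad\|\gamma^\lambda-\gamma^{\lambda'}\|_2\le C\big(L_0|\lambda-\lambda'|+|\lambda-\lambda'|^{1/2}\big).$$

This kernel is positive. Outside $B(2L_0/\lambda)$, its covariance is $\kappa_{r/\lambda}-\kappa_L\ge0$. Inside this disk, $\lambda^a\kappa(\lambda\cdot)\ge cN^{-a/8}$, whereas $\kappa_L\le CN^{-a/4}$ and $|\kappa^\flat-\kappa|\le CN^{-1/192}$.

Put $\lambda(x)=|g'(x/R)|$ and $\gamma_x=\gamma^{\lambda(x)}$. Since $|\lambda(x)-\lambda(y)|\le C|x-y|/R$ for $|x-y|\le N$, the required bound on $\|\gamma_x-\gamma_y\|_2$ holds.

*Step 3: the Möbius identity.* This is the only place where we use that $g$ is Möbius. With $\lambda_{xy}=\sqrt{\lambda(x)\lambda(y)}$, we have
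$$|Rg(x/R)-Rg(y/R)|=\lambda_{xy}\,|x-y|.$$
So the covariance of $(f^\flat)^g$ is exactly
$$\lambda_{xy}^a\,\kappa^\flat(\lambda_{xy}(x-y))=\kappa_L(x-y)+(\gamma^{\lambda_{xy}}*\gamma^{\lambda_{xy}})(x-y).$$
It agrees with the covariance of $G+X_L$ when $|x-y|>L$, and differs from it by $O(R^{-0.45})$ otherwise.

On the lattice, each row of the difference has $O(N^{2.5})$ non-zero entries. So its operator norm is at most $\epsilon=R^{-0.4}$. Hence $(f^\flat)^g$, plus i.i.d. Gaussian noise of variance $\epsilon$, has the law of $G+X_L$ plus an independent Gaussian vector with covariance at most $2\epsilon\,\mathrm{Id}$.

Both added terms are at most $R^{-0.1}$ at every site, with probability $1-O(R^{-2})$. Together with Step 1, this proves the proposition. ∎
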